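\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Tmat}{\mathsf{T}_{\mathrm{mat}}}
\newcommand{\Db}{D_{\mathrm{bulk}}}
\newcommand{\Ds}{D_{\mathrm{spike}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hub}{Hub}

\title{Solving Dense SDP in the Time of One Change of Basis:\\ A Recursive IPM via Random Pinching}
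\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives a recursive interior point method for dense semidefinite programming (SDP). For an $n\times n$ variable and $m=n^a\le n$ constraints, it reaches accuracy $\epsilon$ in
\[
mn^{2+\frac{1}{4(1+a)}+o(1)}\log(1/\epsilon)
\]
expected arithmetic operations. Up to the factor $n^{o(1)}\log(1/\epsilon)$, this is the best known time for multiplying every constraint matrix by one fixed matrix, a step that the classical method performs in each of its $\sqrt n$ iterations. For $m=n$ the input has size $n^3$, and the running time drops from $n^{3.5}$ [Jiang, Kathuria, Lee, Padmanabhan and Song, FOCS 2020] to $n^{3.125}$.

The main tool is a self-reduction. We cut the central path into about $d$ pieces, and traverse each piece by solving polylogarithmically many random block-diagonal SDPs that are about $d$ times smaller.
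\end{abstract}

\section{Introduction}

Semidefinite programs underlie the best known approximation algorithms for max-cut \cite{gw95} and sparsest cut \cite{arv09}, and they are a basic tool in polynomial optimization, control and quantum information. We study the time needed to solve a general dense instance to high accuracy.

\begin{definition}[Semidefinite programming]\label{def:sdp}
The input consists of symmetric matrices $C,A_1,\dots,A_m\in\R^{n\times n}$ and a vector $b\in\R^m$. The task is to maximize $\tr[CX]$ over all $X\succeq0$ with $\tr[A_iX]=b_i$ for every $i\in[m]$.
\end{definition}

For dense linear programs, an entire run of an interior point method (IPM) can be made about as cheap as one of its iterations \cite{cls19,blss20}. Huang, Jiang, Song, Tao and Zhang \cite{hjs22} asked whether SDP can likewise be solved in matrix multiplication time, and showed that it can when $m=\Omega(n^2)$.

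Much less is known for $m\le n$. The algorithm of \cite{jkl20} makes $\sqrt n$ passes over the $mn^2$ input entries. Song and Zhang \cite{sz26} recently replaced $\sqrt n$ by $\sqrt m$. At $m=n$ both take $n^{3.5}$ time, although a single iteration can be done in $n^{3.125}$ time. This leaves the following question:
\begin{center}
\emph{For $m\le n$, can the whole central path be followed for the price of one iteration?}
\end{center}

\paragraph{Our results.}
We show that it can. Let $\Tmat(p,q,r)$ be the time to multiply a $p\times q$ matrix by a $q\times r$ matrix, and let $\omega\le9/4$ \cite{ope26} be the matrix multiplication exponent. A \emph{change of basis} replaces every $A_i$ by $W^\top A_iW$ for one matrix $W$. It takes $O(\Tmat(mn,n,n))$ time, and it is the first step in forming the Newton system.

\begin{theorem}[Main result, informal version of Theorem~\ref{thm:main}]\label{thm:informal}
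An SDP with $m\le n$ constraints can be solved to accuracy $\epsilon$ in expected time\footnote{$O^*(\cdot)$ hides a factor $n^\zeta$, where $\zeta>0$ is an arbitrarily small constant.}
\[
O^*\big((\Tmat(mn,n,n)+n^{3/2}m^{(\omega+1)/2})\cdot\log(1/\epsilon)\big).
\]
For $m=n^a$ this is $O^*(mn^{2+\frac1{4(1+a)}}\log(1/\epsilon))$. For $m=n$ it is $O^*(n^{25/8}\log(1/\epsilon))$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}\hline
{\bf Reference}&{\bf Method}&{\bf Time for $m=n^a\le n$}&{\bf $m=n$}\\\hline
\cite{lsw15,jlsw20}&cutting plane&$m(mn^2+n^\omega)$&$n^4$\\\hline
\cite{jkl20}&log barrier&$\sqrt n(mn^2+n^\omega)$&$n^{3.5}$\\\hline
\cite{hjs22}&robust IPM&$n^{4.5}$&$n^{4.5}$\\\hline
\cite{sz26}&matrix Lee--Sidford barrier&$m^{1.5}n^2+n^\omega$&$n^{3.5}$\\\hline
Theorem~\ref{thm:informal}&recursive IPM&$mn^{2+1/(4+4a)}$&$n^{3.125}$\\\hline
\end{tabular}
\caption{High accuracy solvers for dense SDP. Subpolynomial factors and the polylogarithmic dependence on $1/\epsilon$ are omitted.}
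\end{table}

\begin{remark}
For $m\le n^{4/5}$ the second term is at most $mn^2$, so the time is that of $O^*(\log(1/\epsilon))$ changes of basis, whatever these cost. For every $m\le n$ the exponent equals the best known one for a change of basis \cite{uzn26}. It improves on \cite{sz26} for all $a>(\sqrt3-1)/2\approx0.366$.

We do not reach the ideal bound $mn^2+m^\omega+n^\omega$ proposed in \cite{hjs22}. The remaining factor, $n^{1/8}$ at $m=n$, equals the overhead of rectangular matrix multiplication. Like the earlier bounds, ours counts arithmetic operations rather than bit operations.
\end{remark}

\paragraph{Roadmap.}
Section~\ref{sec:previous} explains the bottleneck of earlier methods, Section~\ref{sec:tech} outlines our approach, and Section~\ref{sec:related} discusses related work. Section~\ref{sec:prelim} fixes notation and tools. Section~\ref{sec:alg} states the algorithm and the formal theorem, which is proved in Sections~\ref{sec:correct} and~\ref{sec:time}. Section~\ref{sec:pinch} analyzes random pinching. Appendix~\ref{sec:init} contains the outer loop.

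\section{An Overview of Previous Techniques}\label{sec:previous}

The dual program minimizes $b^\top y$ subject to $S(y):=\sum_iy_iA_i-C\succeq0$. The barrier method \cite{nn94} follows the minimizer of $\eta b^\top y-\log\det S(y)$ as $\eta$ grows. It needs $O(\sqrt n)$ Newton steps to double $\eta$.

\paragraph{Maintaining the Hessian.}
The algorithms of \cite{jkl20,hjs22} approximate $S$ by a matrix that changes by low rank updates, which amortizes the work on the Hessian. Each step still evaluates $S(y)$ and the gradient $(\tr[S^{-1}A_i])_i$. Both read the whole input, for a total of $mn^{2.5}$ operations.

\paragraph{Changing the barrier.}
The hybrid barrier \cite{nn94,ans00} and the matrix Lee--Sidford barrier \cite{sz26} reduce the number of steps to $(mn)^{1/4}$ and $\sqrt m$. Each step again reads the whole input, so there is no gain at $m=n$.

\section{Our Techniques}\label{sec:tech}

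We do not reduce the number of Newton steps. Instead, almost all of them are taken on instances much smaller than the input.

\paragraph{Cutting the path.}
We measure the distance from the current matrix $S$ to the target $S^*$ by $J(S,S^*)=\tr[S^{-1}S^*+(S^*)^{-1}S-2I]$. Doubling $\eta$ is a problem with $J\le n$. A problem with $J\le K$ can be cut into $O(d)$ consecutive problems with $J\le K/d^2$.

\paragraph{Shrinking each piece.}
Rescale so that $S=I$. When $J\ll n$, the matrix $S^*-I$ is the sum of a low rank part (the \emph{spikes}) and a part of small operator norm (the \emph{bulk}). Rotate at random, keep $d$ diagonal blocks, and multiply them by $d$. After a correction of the trace, each block has nearly the same spikes and the same bulk Frobenius norm. So the average of the $d$ block barriers imitates the original barrier with $d$ times less data. It is again a log barrier, and we can recurse. Each level has $d$ times more problems, each $d$ times smaller, so no level costs much more than the first. Two obstacles remain.

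\paragraph{Obstacle 1: the solver adapts to the randomness.}
We need estimates that hold on the whole span of the $A_i$, whose dimension exceeds the block size, so a union bound fails. We remove a few \emph{heavy} directions, after which an orthonormal basis $B_i$ of the remaining part has small $\sum_iB_i^2$. The heavy directions are copied into every block. The rest has low entropy and is handled by chaining.

\paragraph{Obstacle 2: the solution does not transfer.}
The solution $\wt y$ of the small problem need not be feasible for the large one. We therefore let our iterate be an arbitrary positive definite matrix, and only ask for a direction that reduces $J$ by a constant factor. We read the bulk of this direction from $\wt y$. We read its spikes from the extreme eigenspaces of the small problem's slack matrix.

\section{Related Work}\label{sec:related}

\paragraph{Geometry of IPMs.}
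Permenter \cite{per23} analyzes an IPM through the divergence $J$, with iterates that are exactly complementary but not feasible. We adopt both features. Lemma~\ref{lem:path} is in the spirit of the length estimates of Nesterov and Todd \cite{nt02}.

\paragraph{Sketching.}
Andoni and Nguyen \cite{an13} and Swartworth and Woodruff \cite{sw23} estimate the eigenvalues of one matrix from a two-sided sketch, and the latter also correct for the trace. Bluhm and Stilck Fran\c{c}a \cite{bf17} sketch an SDP by a positive map to approximate its value. The Newton sketch \cite{pw17} compresses the Hessian but uses exact gradients. Our entropy bound follows the use of Sudakov's inequalities in \cite{blm89}. The determinant potential for heavy directions resembles the outlier removal of \cite{dv04}.

\paragraph{Simpler cones and recursion.}
Solving an SDP by alternating changes of basis with optimization over simpler cones was proposed by Ahmadi and Hall \cite{ah17}, and made convergent in \cite{rs22,kk23}. Those methods use inner approximations of the cone, whereas our small problems are neither inner nor outer approximations. Recursive compression combined with iterative refinement is familiar from Laplacian solvers \cite{st04}.

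\section{Preliminary}\label{sec:prelim}

\subsection{Notations}

\paragraph{Conventions.}
We count arithmetic operations on real numbers. As in \cite{jkl20,hjs22}, a spectral decomposition of order $r$ is charged $r^{\omega+o(1)}$. A Gaussian sample has unit cost.

Fix a large integer $\ell$. After padding, $n=(d+1)^\ell$ for a power of two $d$. The notation $\wt O(\cdot)$ hides powers of $\log n$. Constants in $O(\cdot)$ and $\wt O(\cdot)$ may depend on $\ell$, but \emph{the exponent in $d^{O(1)}$ never does}. We assume that $n$ is large, so every polylogarithmic factor is below $d$. We omit the $o(1)$ in matrix multiplication exponents. ``With high probability'' means with probability at least $1-n^{-20}$.

\paragraph{Block spaces.}
A \emph{block space} consists of all symmetric block-diagonal matrices with given block sizes $r_j$. It carries weights $w_j$ with $\sum_jw_j=1$, and each pair $(r_j,w_j)$ equals $(2^i(d+1)^{\ell-i},d^{-i})$ for some $i\le\ell$. Thus $w_j\ge1/n$, $r_j=\Theta(nw_j)$ and $\sum_jr_j=O(n)$. A \emph{class} is the set of all blocks of one size. The \emph{storage} is $N=\sum_jr_j^2$.

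We use the weighted trace $\tau(A)=\sum_jw_j\tr A_j$ and the weighted rank $\rk A=\sum_jw_j\rank A_j$. Put $\langle A,B\rangle=\tau(AB)$, $\|A\|_1=\tau(|A|)$ and $\|A\|_2^2=\tau(A^2)$. Adjoints refer to this inner product. The unweighted operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. Define
\begin{gather*}
\Phi(A)=\tau(A-\log(I+A)),\qquad \Hub(A)=\tau(\sqrt{I+A^2}-I),\qquad \Psi(A)=\tau(\min(A^2,I)),\\
\|A\|_{(K)}=\min\{\|P\|_1/K+\|E\|_2/\sqrt K:\ A=P+E\}.
\end{gather*}
The norm dual to $\|\cdot\|_{(K)}$ is $\max\{K\|\cdot\|,\sqrt K\|\cdot\|_2\}$.

\begin{fact}[Comparisons]\label{fac:compare}
Write $\tau(\min(A^2,|A|))=\beta K$ and $\|A\|_{(K)}=\alpha$.
\begin{enumerate}
\item We have $\alpha\le\beta+\sqrt\beta$ and $\beta K/3\le\Hub(A)\le(\alpha+\alpha^2)K$. If $A\succ-I$ then $\beta K\le4\Phi(A)$.
\item We have $\Psi(A)=\min_B(\rk B+\|A-B\|_2^2)$. Hence $\Psi(A+A')\le2\Psi(A)+2\Psi(A')$.
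\end{enumerate}
\end{fact}
\begin{proof}
For $\alpha\le\beta+\sqrt\beta$, split the spectrum at absolute value $1$. The upper bound on $\Hub$ follows from $\Hub(P+E)\le\|P\|_1+\|E\|_2^2/2$. The other bounds in Part 1 are scalar inequalities. Part 2 is the Eckart--Young theorem.
\end{proof}

\subsection{Tools: Centering problems}

\begin{definition}[Instance and center]
An \emph{instance} is a triple $\I=(\A,C,b)$, where $\A$ is an injective linear map from $\R^m$ to a block space, $C$ lies in that space, and $b\in\R^m$. Put $S(y)=\A y-C$. A \emph{feasible pair} consists of $X\succ0$ with $\A^*X=b$ and $S=S(y)\succ0$. The \emph{center} $S^*$ is the value of $S(y)$ at the minimizer of $f(y)=b^\top y-\tau(\log S(y))$. Equivalently, $((S^*)^{-1},S^*)$ is a feasible pair. We call $y$ \emph{accurate} if $(1-n^{-10})S^*\preceq S(y)\preceq(1+n^{-10})S^*$.
\end{definition}

For positive definite matrices define
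\begin{align*}
J(S,S')&=\tau(S^{-1}S'+S'^{-1}S-2I)=-\langle S'^{-1}-S^{-1},S'-S\rangle,\\
G(X,S)&=\tau(XS-I-\log X-\log S)=\Phi(X-I)+\Phi(S-I)+\langle X-I,S-I\rangle.
\end{align*}
Both are nonnegative, and $G(X,S)=\Phi(X^{1/2}SX^{1/2}-I)$. To \emph{rescale by $S$} is to apply $A\mapsto S^{-1/2}AS^{-1/2}$ to $\A$ and $C$. This sends $S$ to $I$ and preserves $J$, the minimizer of $f$, and accuracy.

\begin{fact}[Properties of the gap]\label{fac:gap}
\leavevmode
\begin{enumerate}
\item If $(X,S)$ is a feasible pair, the center exists and $G(X,S)=G(X,S^*)+G((S^*)^{-1},S)$.
\item If $X,S\succ0$ and $\Xi\preceq\lambda X$ is a projection, then $\langle\Xi,S\rangle\le2\lambda(G(X,S)+\tau(\Xi))$.
\end{enumerate}
\end{fact}
\begin{proof}
Up to a constant, $f(y)$ equals $G(X,S(y))$, which has compact sublevel sets. The two sides of the identity differ by $\langle X-(S^*)^{-1},S-S^*\rangle=0$. For Part 2, let $A=\Xi/(2\lambda)\preceq X/2$. Then $0\le G(X-A,S)\le G(X,S)-\langle A,S\rangle+\tau(\Xi)\log2$.
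\end{proof}

\subsection{Tools: Probability}

\begin{fact}[Gaussian series, \cite{tro15}]\label{fac:series}
Let $M$ be a centered Gaussian matrix with dimensions $O(n)$, and let $v=\max\{\|\E MM^\top\|,\|\E M^\top M\|\}$. Then $\|M\|=O(\sqrt{v\log n})$ in expectation and with high probability.
\end{fact}

\begin{fact}[Concentration for rotations, \cite{mec19}]\label{fac:haar}
If a smooth function on a product of copies of $SO(p)$ has gradient of Frobenius norm at most $\beta$, then under Haar measure its deviation from its mean is subgaussian with parameter $O(\beta/\sqrt p)$.
\end{fact}

\begin{fact}[Sudakov, dual Sudakov and Dudley, \cite{lt91}]\label{fac:chain}
Let $g$ be a standard Gaussian vector.
\begin{enumerate}
\item A set $V$ is covered by $\exp(O((\E\sup_{v\in V}g^\top v)^2/t^2))$ Euclidean balls of radius $t$.
\item For a seminorm $\mathsf p$, the Euclidean unit ball is covered by $\exp(O((\E\,\mathsf p(g))^2/t^2))$ balls of $\mathsf p$-radius $t$.
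\item Let $X_e$ be a centered process with $X_0=0$ and subgaussian increments for a pseudometric with covering numbers $\mathsf N(t)$. Then $\E\sup_e|X_e|=O(\int_0^\infty\sqrt{\log\mathsf N(t)}\,\mathrm dt)$.
\end{enumerate}
\end{fact}

\begin{fact}[Sparse subspace embedding, \cite{coh16}]\label{fac:embed}
Given $M\in\R^{N\times m}$ with $N,m\le n^{O(1)}$, in time $\wt O(Nm+m^\omega)$ one can compute $H$ such that $\frac12M^\top M\preceq H\preceq M^\top M$ with high probability.
\end{fact}

\subsection{Tools: Fast matrix multiplication}

Let $m=\Theta(n^a)$ with $0\le a\le1$, and define $\gamma\ge0$ by $\Tmat(n^{1+a},n,n)=n^{2+a+\gamma+o(1)}$.

\begin{fact}[\cite{ope26}, {\cite[Corollary 1.2]{uzn26}}]\label{fac:mm}
We have $\omega\le9/4$ and $\gamma\le\frac1{4(1+a)}$.
\end{fact}

A change of basis on a block of size $r\le n$ costs $O(mr^{2+\gamma})$, by treating $r^a$ matrices at a time. So a change of basis on blocks of total storage $N$ costs $O(mNn^\gamma)$. Similarly, cutting the inner dimension into pieces of length $m^{1+a}$ gives $\Tmat(m,n^2,m)=O(mn^{2+\gamma})$.

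\section{Our Algorithm and Result}\label{sec:alg}

\begin{theorem}[Main result]\label{thm:main}
Consider an SDP as in Definition~\ref{def:sdp} with $m\le n$ linearly independent constraint matrices and an optimal solution $X^*$. Suppose we are given $R$ such that $\|X\|\le R$ for every feasible $X$, and let $0<\epsilon\le1/2$. There is a randomized algorithm that outputs $X\succeq0$ with
\begin{equation}\label{eq:output}
\tr[CX]\ge\tr[CX^*]-\epsilon\|C\|R,\qquad\sum_{i=1}^m|\tr[A_iX]-b_i|\le4n\epsilon\sum_{i=1}^m\big(R\|A_i\|_*+|b_i|\big).
\end{equation}
Its expected running time is
\[
O^*\big((mn^{2+\gamma}+n^{3/2}m^{(\omega+1)/2})\log(1/\epsilon)\big)\le O^*\big(mn^{2+\frac1{4(1+a)}}\log(1/\epsilon)\big).
\]
\end{theorem}
\begin{proof}
Lemma~\ref{lem:outer} reduces the problem to an expected $O(\log(n/\epsilon))$ calls of $\textsc{Center}(\cdot,\cdot,0)$. Theorem~\ref{thm:correct} shows that these calls succeed, and Theorem~\ref{thm:time} bounds their cost. The factor $d^{O(1)}=n^{O(1/\ell)}$ is below $n^\zeta$ for large $\ell$. The last inequality follows from Fact~\ref{fac:mm} and $\frac{5a}8-\frac12\le\frac18\le\frac1{4(1+a)}$.
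\end{proof}

\paragraph{Parameters.}
Put $\delta=d^{-24}$, $\theta=1-\delta$, $\varepsilon=d^{-100}$ and $\Lambda=d^{C_0}$, where $C_0$ is a large absolute constant. The constants $c_0,c_1>0$ are small. Level $i$ of the recursion has
\[
K_i=n/d^{2i},\qquad s_i=n/d^i=\sqrt{nK_i}.
\]
The last level $i^*$ is the largest $i\le\ell$ with $s_i\ge m^{\omega-1}/n$. We also use the odd function
\[
\chi(x)=\int_1^{2d^4}\frac{x}{t^2+x^2}\,\mathrm dt.
\]

\begin{definition}[Random pinching]\label{def:pinch}
The input is a subspace $L$ of a block space, with $\dim L\le m+1$, and a number $K_+$. For a class of size $r$ and weight $w$, put
\[
\sigma=\frac{r}{\Lambda(1+K_+/w)},\qquad h=\frac r{d+1}.
\]
If $\sigma\ge d$, apply Lemma~\ref{lem:heavy} to the restriction of $L$ to the class, obtaining a block-diagonal projection $\Pi_0$. A block of the class is \emph{split} if $\sigma\ge d$ and the kernel of $\Pi_0$ in that block has dimension at most $h$.

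In a split block, choose $U\in\R^{r\times h}$ with orthonormal columns whose span contains this kernel, and let $\Pi=I-UU^\top$. Rotate an orthonormal basis of the range of $\Pi$ by an independent Haar element of $SO(dh)$, and write the result as $Q=[Q_1,\dots,Q_d]$ with $Q_q\in\R^{r\times h}$. Put $W_q=[U,\sqrt d\,Q_q]$ and $\mu(A)=\tr[\Pi A]/(dh)$. The block is replaced by $d$ blocks of size $2h$ and weight $w/d$, through the maps
\[
(\T_0A)_q=W_q^\top AW_q,\qquad(\T A)_q=(\T_0A)_q-(d-\sqrt d)\,\mu(A)\diag(0,I_h),\qquad q\in[d].
\]
On unsplit blocks, $\T$ and $\T_0$ are the identity and $\Pi=0$.
\end{definition}

\begin{algorithm}[!ht]
\caption{The recursive IPM. \textsc{Newton} is given by Lemma~\ref{lem:newton}.}
\begin{algorithmic}[1]
\Procedure{Center}{$\I,S,i$}\Comment{Promise: $J(S,S^*)\le K_i$}
\State Rescale $\I$ by $S$, call the result $(\A,C,b)$, and set $S\gets I$
\State For $t\in[0,1]$ let $\I_t=(\A,\ tC-(1-t)I,\ tb+(1-t)\A^*I)$
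\State $K'\gets K_{i+1}/12$ if $i<i^*$, and $K'\gets c_0d^{-i}$ if $i=i^*$
\State Start a list of intervals with the single entry $[0,1]$
\For{at most $13\sqrt{K_i/K'}$ steps, and while $J(I,S)\le2K_i$}
\State Remove the leftmost interval $[t,t']$ from the list
\State Call $\textsc{Refine}(\I_{t'},S,i)$ if $i<i^*$, and $\textsc{Newton}(\I_{t'},S)$ if $i=i^*$
\State If the call fails, put the two halves of $[t,t']$ on the list
\State If it returns $y$, set $S\gets S(y)$ in $\I_{t'}$; if also $t'=1$, \Return $y$
\EndFor
\State \Return failure
\EndProcedure
\Procedure{Refine}{$\I,S,i$}\Comment{Promise: $J(S,S^*)\le K_{i+1}/12$}
\For{$\lceil\log^2n\rceil$ attempts, each starting from $S'\gets S$}
\For{$\lceil\log^2n\rceil$ rounds}
\State Let $\I'$ be $\I$ rescaled by $S'$; if $\textsc{Newton}(\I',I)$ returns $y$, \Return $y$
\State $S'\gets S'^{1/2}(I+c_1\cdot\textsc{Direction}(\I',i))S'^{1/2}$
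\EndFor
\EndFor
\State \Return failure
\EndProcedure
\Procedure{Direction}{$(\A,C,b),i$}\Comment{Returns $0$ if any step fails}
\State Draw $\T,\T_0$ for $L=\mathrm{range}(\A)+\R(C+I)$ and $K_+=K_{i+1}$
\State $\wt\I\gets\big(\T\A,\ \theta\T(C+I)-I,\ (\T\A)^*I+\theta(b-\A^*I)\big)$
\State $\wt y\gets\textsc{Center}(\wt\I,I,i+1)$
\State $\wh A\gets\A\wt y-\theta(C+I)$, \quad $\wt S\gets I+\T\wh A$\Comment{$\wt S$ is the slack of $\wt y$ in $\wt\I$}
\State Let $\Xi_+,\Xi_-$ be the spectral projections of $\wt S$ for $(d^2,\infty)$ and $(0,d^{-2})$
\State $\Db\gets\chi(\wh A)$, \quad $\Ds\gets\T_0^*(\Xi_+-\Xi_-)$
\State \Return $\Db+5\Ds$
\EndProcedure
\end{algorithmic}
\end{algorithm}

We use the pinching only through the next two statements and the storage bound of Lemma~\ref{lem:storage}.

\begin{fact}[The map $\T_0$]\label{fac:T0}
The maps $\T_0$ and $\T_0^*$ are completely positive, with $\T_0^*I=I$ and $\T_0I\preceq dI$. The map $\T_0$ preserves $\tau$ and does not increase $\rk$. The map $\T_0^*$ does not increase $\|\cdot\|$, and it increases each of $\rk$, $\|\cdot\|_1$ and $\|\cdot\|_2^2$ by a factor of at most $d$.
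\end{fact}
\begin{proof}
On a split block, $\T_0^*\wt A=\frac1d\sum_qW_q\wt A_qW_q^\top$, while $\frac1d\sum_qW_qW_q^\top=I$ and $W_q^\top W_q\preceq dI$. All claims follow, the last by Kadison's inequality $(\T_0^*\wt A)^2\preceq\T_0^*(\wt A^2)$.
\end{proof}

\begin{theorem}[Pinching guarantees]\label{thm:pinch}
Let $n^{-2}\le K\le K_+$, and fix $A\succ-I$ with $\Phi(A)\le K$. With probability $1-O(1/d)$, the following hold.
\begin{enumerate}
\item We have $\|\T A-\T_0A\|\le\varepsilon$. Moreover, if $\|Z\|\le d^2\varepsilon$, $\|Z\|_2\le d^2\varepsilon\sqrt K$ and $0\le t\le1-\delta/2$, then $t(\T A+Z)\succ-I$ and $\Phi(t(\T A+Z))\le\Phi(A)+\delta K/2$.
\item For all $e\in L$, $|\langle\T A,\T e\rangle-\langle A,e\rangle|\le\varepsilon K\|e\|_{(K)}$.
\item For all $e\in L$, $\|e\|_{(K)}\le4d\|\T e\|_{(K)}$. If $\|e\|_{(K)}\le1$, then also $\Psi(e)=O(d\,\Psi(\T e)+\varepsilon K)$.
\end{enumerate}
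\end{theorem}

The proof is in Section~\ref{sec:pinch}.

\section{Correctness}\label{sec:correct}

Each level splits a block at most once, so all weights at level $i$ are at least $d^{-i}$.

\begin{theorem}[Correctness of \textsc{Center}]\label{thm:correct}
If an instance $\I$ at level $i$ has a center with $J(S,S^*)\le K_i$, then $\textsc{Center}(\I,S,i)$ returns an accurate vector with probability at least $1-n^{-10}$.
\end{theorem}
\begin{proof}
We use downward induction on $i$. We first claim that a call to \textsc{Refine} or \textsc{Newton} returns an accurate vector with probability $1-n^{-19}$ if its starting matrix is within divergence $K'$ of the center. For $i=i^*$ this is Lemma~\ref{lem:newton}. For $i<i^*$, Lemma~\ref{lem:contract} shows that each round reduces the divergence by a constant factor with probability $1-O(1/d)$, as long as it exceeds $c_0/n$. Below that value \textsc{Newton} succeeds. So each attempt succeeds with probability at least $1/2$, and the claim follows.

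Every returned vector comes from \textsc{Newton}, so we may assume that all are accurate. Let $S_t$ be the center of $\I_t$. Replacing $S_t$ by the slack of an accurate vector changes a divergence of size at most $n$ by $O(n^{-9})$. Hence only intervals with $J(S_t,S_{t'})>K'/2$ are halved. By Lemma~\ref{lem:path}, the condition $J(I,S)\le2K_i$ always holds, and at most $1+8\sqrt{2K_i/K'}\le13\sqrt{K_i/K'}$ intervals are tried.
\end{proof}

\subsection{Newton steps and the path}

\begin{lemma}[Local solver]\label{lem:newton}
There is a procedure $\textsc{Newton}(\I,S)$ such that, with high probability, any vector it returns is accurate, and it returns a vector whenever $J(S,S^*)\le c_0w$, where $w=\min_jw_j$. It takes time $\wt O(mN+m^\omega+\sum_jr_j^\omega)$, plus a change of basis on the blocks where $S$ has an eigenvalue outside $[1/2,2]$.
\end{lemma}
\begin{proof}
Rescale only those blocks, so that $I/2\preceq S\preceq2I$. Apply Fact~\ref{fac:embed} to the columns of $\A$ together with $C+S$. This gives a matrix $H$ within a constant factor of $\A^*\A$, and a vector $y_0$ that minimizes $\|S(y)-S\|_2$ up to a constant factor. From $y_0$, take $O(\log n)$ steps $y\gets y-cH^{-1}\nabla f(y)$ with a small constant $c$. Return $y$ if all iterates satisfy $I/4\preceq S(y)\preceq4I$ and the last has $\|\nabla f(y)\|_{H^{-1}}\le n^{-12}$. Otherwise fail.

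On the region $I/4\preceq S(y)\preceq4I$, the Hessian of $f$ is within a constant factor of $H$. If $J(S,S^*)\le c_0w$, then $\|S^*-S\|_2$ and $\|y_0-y^*\|_H$ are $O(\sqrt{c_0w})$. Since $\|A\|\le\|A\|_2/\sqrt w$, for small $c_0$ the region contains the $H$-ball about $y^*$ through $y_0$. Gradient descent stays in this ball and converges linearly, so the test is passed.

Conversely, if the test is passed, the self-concordant function $f/w$ has Newton decrement $O(n^{-11.5})$ at $y$. It then has a minimizer within local distance $O(n^{-11.5})$ \cite{nn94}, so $y$ is accurate.
\end{proof}

\begin{lemma}[Cutting the path]\label{lem:path}
Suppose $J(I,S^*)\le K$. Every $\I_t$ has a center $S_t$, and $J(I,S_t)\le K$. For $\kappa\le K$, at most $4\sqrt{K/\kappa}$ dyadic intervals $[t,t']$ have $J(S_t,S_{t'})>\kappa$.
\end{lemma}
\begin{proof}
Let $\Delta=S^*-I$ and $Y=(S^*)^{-1}-I$. The pair $(I+tY,I+t\Delta)$ is feasible for $\I_t$, so $S_t$ exists. For $t<t'$, the matrix $S_{t'}-S_t-(t'-t)\Delta$ lies in the range of $\A$, and $S_{t'}^{-1}-S_t^{-1}-(t'-t)Y$ lies in the kernel of $\A^*$. Expanding their inner product gives
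\[
J(S_t,S_{t'})=(t'-t)(\mathcal E(t')-\mathcal E(t)),\qquad\mathcal E(t):=t\langle Y,\Delta\rangle-\langle S_t^{-1},\Delta\rangle-\langle Y,S_t\rangle.
\]
So $\mathcal E$ is nondecreasing, with total increase $J(I,S^*)\le K$. This gives $J(I,S_t)\le K$. It also shows that at most $\min\{2^j,2^{-j}K/\kappa\}$ dyadic intervals of length $2^{-j}$ have divergence above $\kappa$. Summing over $j$ completes the proof.
\end{proof}

\subsection{The center of the pinched instance}

The rest of this section proves the following lemma.

\begin{lemma}[Contraction]\label{lem:contract}
Assume Theorem~\ref{thm:correct} at level $i+1$, and suppose that $K:=J(I,S^*)$ lies in $[c_0/n,K_{i+1}/12]$. With probability $1-O(1/d)$, the output $D$ of \textsc{Direction} satisfies $J(I+c_1D,S^*)\le(1-c_1/20)K$.
\end{lemma}

Put $\Delta=S^*-I\in L$ and $Y=(S^*)^{-1}-I$. Then
\[
\Phi(\Delta)+\Phi(Y)=K=-\langle Y,\Delta\rangle.
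\]
We assume the conclusions of Theorem~\ref{thm:pinch} for both $A=\Delta$ and $A=Y$. By Part 3, $\T$ is injective on $L$, so $\wt\I$ is an instance.

By Parts 2 and 3, the linear functional $\T e\mapsto\langle Y,e\rangle-\langle\T Y,\T e\rangle$ on $\T L$ has norm at most $4d\varepsilon K$ with respect to $\|\cdot\|_{(K)}$. By the Hahn--Banach theorem, it is represented by a matrix $Z$ with $\|Z\|\le4d\varepsilon$ and $\|Z\|_2\le4d\varepsilon\sqrt K$. Define
\[
\wh\Delta=\T\Delta,\qquad\wh Y=\T Y+Z,\qquad \overline S=I+\theta\wh\Delta,\qquad \overline X=I+\theta\wh Y.
\]
Then $\langle\wh Y,\T e\rangle=\langle Y,e\rangle$ for all $e\in L$. In particular $\langle\wh Y,\wh\Delta\rangle=-K$.

\begin{lemma}[Pinched center]\label{lem:child}
The instance $\wt\I$ has a center $\wt S^*$, and
\[
J(I,\wt S^*)\le12K,\qquad G(\overline X,\wt S^*)+G((\wt S^*)^{-1},\overline S)\le3\delta K.
\]
\end{lemma}
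\begin{proof}
By Part 1, $\overline X$ and $\overline S$ are positive definite. If $S^*=S(y^*)$, then $\overline S$ is the slack of $\theta y^*$ in $\wt\I$. Also $(\T\A)^*\wh Y=\A^*Y=b-\A^*I$. So $(\overline X,\overline S)$ is a feasible pair for $\wt\I$. By Part 1 again,
\[
G(\overline X,\overline S)=\Phi(\theta\wh Y)+\Phi(\theta\wh\Delta)-\theta^2K\le K+\delta K-\theta^2K\le3\delta K.
\]
Fact~\ref{fac:gap} gives the existence of $\wt S^*$ and the second bound.

Let $\wt\Delta=\wt S^*-I$. From $G(\overline X,\wt S^*)\le G(\overline X,\overline S)$ we get
\[
\Phi(\wt\Delta)+\theta\langle\wh Y,\wt\Delta\rangle\le\Phi(\theta\wh\Delta)-\theta^2K\le-\Phi(Y)+\tfrac52\delta K.
\]
On the other hand, let $t=1-\delta/2$, so that $\theta/t\le1-\delta/2$. Since $G(I+t\wh Y,\wt S^*)\ge0$,
\[
\theta\langle\wh Y,\wt\Delta\rangle\ge-\tfrac\theta t\big(\Phi(\wt\Delta)+\Phi(t\wh Y)\big)\ge-(1-\tfrac\delta2)\Phi(\wt\Delta)-\Phi(Y)-\tfrac12\delta K.
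\]
Together these give $\Phi(\wt\Delta)\le6K$. Exchanging primal and dual gives $\Phi((\wt S^*)^{-1}-I)\le6K$. The sum of the two quantities is $J(I,\wt S^*)$.
\end{proof}

So the promise of the recursive call holds, and we may assume that $\wt y$ is accurate. Passing from $\wt S^*$ to $\wt S$ changes the quantities in Lemma~\ref{lem:child} by $O(n^{-9})$. With $\wt X=\wt S^{-1}$ we obtain
\begin{equation}\label{eq:child}
J(I,\wt S)\le13K,\qquad G(\overline X,\wt S)+G(\wt X,\overline S)\le4\delta K.
\end{equation}

Call an eigenvalue of $S^*$ \emph{moderate} if it lies in $[d^{-4},d^4]$, and \emph{extreme} otherwise. Let $K=K_{\rm mod}+K_{\rm ext}$ be the corresponding split of $\tau(S^*+(S^*)^{-1}-2I)$.

\subsection{Recovering the bulk}

\begin{lemma}[Bulk]\label{lem:bulk}
We have $\|\Db\|\le2$, $\|\Db\|_2^2=O(K)$ and
\[
\langle\Db,\Delta-Y\rangle\ge K_{\rm mod}/10-4K_{\rm ext}-o(K).
\]
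\end{lemma}
\begin{proof}
Let $e=\wh A-\theta\Delta\in L$. Then $-\T e=\overline S-\wt S=\wt S^{1/2}F\wt S^{1/2}$ for a matrix $F$ with $\Phi(F)=G(\wt X,\overline S)$, so $\Psi(F)=O(\delta K)$. Let $V=\min(\wt S,d^8I)^{1/2}$. By Eq.~\eqref{eq:child}, $\rk(\wt S^{1/2}-V)=O(K/d^8)$. Part 2 of Fact~\ref{fac:compare} gives
\[
\Psi(\T e)\le\Psi(VFV)+O(K/d^8)\le d^{16}\Psi(F)+O(K/d^8)=O(K/d^8).
\]
Both $\Phi(\wt S-I)$ and $\Phi(\overline S-I)$ are $O(K)$. Hence $\|\T e\|_{(K)}=O(1)$, and $\|e\|_{(K)}\le\beta$ for some $1\le\beta=O(d)$. Applying Part 3 of Theorem~\ref{thm:pinch} to $e/\beta$, we get $\Psi(e)\le\beta^2\Psi(e/\beta)=O(K/d^5)$.

Next, $\chi(A)=\int_1^{2d^4}\mathrm{Re}\,(A-\mathrm it)^{-1}\mathrm dt$. Adding $B$ to $A$ changes the resolvent by at most $\min\{\|B\|_2/t^2,\,2\sqrt{\rk B}/t\}$ in the weighted Frobenius norm. Therefore
\begin{equation}\label{eq:bulk}
\|\Db-\chi(\theta\Delta)\|_2=O(\log n)\sqrt{\Psi(e)}=o(\sqrt K/d^2).
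\end{equation}
Since $|\chi(x)|\le\min\{2,|x|\}$, the two norm bounds follow.

For $|x|\le d^4$ we have $|\chi(x)|\ge\min\{1,|x|\}/5$, by integrating over $[t_0,2t_0]$ with $t_0=\max\{1,|x|\}$. So a moderate eigenvalue $x$ satisfies
\[
\chi(\theta(x-1))\cdot(x-1/x)\ge\tfrac1{10}(x+1/x-2),\qquad(x-1/x)^2\le4d^4(x+1/x-2).
\]
By Eq.~\eqref{eq:bulk} and Cauchy--Schwarz, the moderate part of $\Delta-Y$ contributes at least $K_{\rm mod}/10-o(K)$. The extreme part has $\|\cdot\|_1$ at most $2K_{\rm ext}$, so it contributes at least $-4K_{\rm ext}$.
\end{proof}

\subsection{Recovering the spikes}

\begin{lemma}[Spikes]\label{lem:spike}
We have $\|\Ds\|\le1$, $\|\Ds\|_2^2=O(K/d)$ and $\langle\Ds,\Delta-Y\rangle\ge K_{\rm ext}-O(K/d)$.
\end{lemma}
\begin{proof}
By Eq.~\eqref{eq:child}, $\tau(\Xi_\pm)=O(K/d^2)$. The norm bounds now follow from Fact~\ref{fac:T0}.

Let $P\succeq0$ be the part of $\Delta$ on which $S^*$ exceeds $d^4$, and put $\wt P=\T_0P\succeq0$. Then $\tau(\wt P)=\tau(P)$ and $\rk\wt P=O(K/d^4)$. Since $\Delta\succeq P-I$ and $\|\T_0\Delta-\wh\Delta\|\le1$,
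\begin{equation}\label{eq:sandwich}
\wt P-dI\preceq\T_0\Delta\preceq2\overline S.
\end{equation}
As $\Xi_-\preceq\wt X$, Part 2 of Fact~\ref{fac:gap} gives $\langle\Xi_-,\T_0\Delta\rangle\le2\langle\Xi_-,\overline S\rangle=O(K/d^2)$.

Let $\Xi$ be the projection onto the range of $(I-\Xi_+)\wt P(I-\Xi_+)$. Then $\tau(\Xi)=O(K/d^4)$ and $\Xi\preceq I-\Xi_+\preceq d^2\wt X$. Hence
\[
\langle I-\Xi_+,\wt P\rangle=\langle\Xi,\wt P\rangle\le2\langle\Xi,\overline S\rangle+d\tau(\Xi)\le4d^2(4\delta K+\tau(\Xi))+d\tau(\Xi)=O(K/d^2),
\]
where the second step uses Eq.~\eqref{eq:sandwich}, and the third uses Fact~\ref{fac:gap} and Eq.~\eqref{eq:child}. It follows that
\[
\langle\Ds,\Delta\rangle=\langle\Xi_+-\Xi_-,\T_0\Delta\rangle\ge\langle\Xi_+,\wt P\rangle-d\tau(\Xi_+)-O(K/d^2)\ge\tau(P)-O(K/d).
\]
Exchange $(\Delta,\overline S,\wt X,\Xi_+)$ with $(Y,\overline X,\wt S,\Xi_-)$. The same argument gives $-\langle\Ds,Y\rangle\ge\tau(P')-O(K/d)$, where $P'$ is the part of $Y$ on which $S^*$ is below $d^{-4}$. Finally, $\tau(P)+\tau(P')\ge K_{\rm ext}$.
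\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
By Lemmas~\ref{lem:bulk} and~\ref{lem:spike}, $\|D\|\le7$, $\|D\|_2^2=O(K)$ and $\langle D,\Delta-Y\rangle\ge K/11$. Moreover,
\[
\langle D^2,S^*\rangle\le2\|D\|_2^2+49\,\tau((S^*-2I)_+)=O(K).
\]
For small $c_1$ we have $(I+c_1D)^{-1}\preceq I-c_1D+2c_1^2D^2$, and so
\[
J(I+c_1D,S^*)\le K-c_1\langle D,\Delta-Y\rangle+2c_1^2\langle D^2,S^*\rangle\le(1-c_1/20)K.\qedhere
\]
\end{proof}

\section{Time Analysis}\label{sec:time}

All loops have fixed lengths, and a step that meets a singular matrix reports failure. So the bounds of this section hold whether or not the promises do.

\begin{theorem}[Running time]\label{thm:time}
On an instance with one $n\times n$ block, $\textsc{Center}(\cdot,\cdot,0)$ takes time $d^{O(1)}(mn^{2+\gamma}+n^{3/2}m^{(\omega+1)/2})$.
\end{theorem}
\begin{proof}
A call at level $i<i^*$ makes $\wt O(d)$ calls at level $i+1$. There are at most $\ell+1$ levels, so level $i$ has $\wt O(d^i)=\wt O(n/s_i)$ calls. By Lemma~\ref{lem:storage}, each has storage $d^{O(1)}ns_i$. Write $s=s_{i^*}$.

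{\bf 1. Upper levels.} Apart from its recursive calls, a call at level $i<i^*$ performs $d^{O(1)}$ changes of basis, blockwise spectral decompositions, subspace embeddings and $m\times m$ factorizations. So the level costs
\[
d^{O(1)}\cdot\frac n{s_i}\cdot(m\cdot ns_i\cdot n^\gamma+m^\omega)\le d^{O(1)}(mn^{2+\gamma}+nm^\omega/s).
\]
The same bound covers the initial rescalings at level $i^*$.

{\bf 2. Last level.} Here $K_{i^*}/K'=s/c_0$, so \textsc{Newton} is called $\wt O(n/\sqrt s)$ times in total. Each call has $J(I,S)\le2K_{i^*}$. The blocks where $S$ has an eigenvalue outside $[1/2,2]$ therefore have total weight at most $4K_{i^*}$. Their total dimension is $O(nK_{i^*})=O(s^2)$, and their storage is $O(s^4)$. By Lemma~\ref{lem:newton} and $\sum_jr_j^\omega\le Nn^{\omega-2}$, these calls cost
\[
d^{O(1)}\big(mn^2\sqrt s+nm^\omega/\sqrt s+n^\omega\sqrt s+mn^{1+\gamma}s^{7/2}\big).
\]

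If $m^{\omega-1}\le n$, then $1\le s\le d$ and every term is at most $d^{O(1)}mn^{2+\gamma}$. Otherwise $m^{\omega-1}/n\le s\le d\,m^{\omega-1}/n\le dn^{1/4}$ and $m\ge n^{4/5}$. The first three terms are then at most $d^{O(1)}n^{3/2}m^{(\omega+1)/2}$, and the fourth is at most $d^{O(1)}mn^{2+\gamma}$.
\end{proof}

\begin{lemma}[Storage]\label{lem:storage}
Every instance at level $i$ has storage $N_i=\wt O(d\Lambda ns_i)$.
\end{lemma}
\begin{proof}
We have $N_0=n^2=ns_0$. Consider a pinching at level $i$, and a class of size $r$ and weight $w$. Put $s=s_{i+1}\ge1$ and $k=K_{i+1}/w=O(s^2/r)$.

If $\sigma<d$, then $r<d\Lambda(1+k)$. So $r=O(d\Lambda s)$, and the class has storage $O(nr)=O(d\Lambda ns)$.

If $\sigma\ge d$, then $k\le r$, so $k=O(s)$. By Lemma~\ref{lem:heavy}, only $\wt O(m/(\sigma h))$ blocks of the class stay unsplit. Their storage is $\wt O(dmr/\sigma)=\wt O(d\Lambda m(1+k))=\wt O(d\Lambda ns)$, using $m\le n$.

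A split block goes from storage $r^2$ to $d(2h)^2\le4r^2/d$. Hence $N_{i+1}\le4N_i/d+\wt O(d\Lambda ns_{i+1})$, and the lemma follows by induction.
\end{proof}

\section{The Random Pinching Framework}\label{sec:pinch}

In this section we construct $\Pi_0$ and prove Theorem~\ref{thm:pinch}.

\subsection{Removing heavy directions}

Let $V$ be a space of matrices supported on one class, with $\dim V\le m+1$. For a block-diagonal projection $\Pi$, consider the quadratic form
\[
F_\Pi(e)=\|\Pi e\Pi\|_F^2+n^{-2}\|e\|_F^2,\qquad e\in V.
\]
For an $F_\Pi$-orthonormal basis $(e_i)$, put $B_i=\Pi e_i\Pi$ and $\Sigma_\Pi=\sum_iB_i^2$. The matrix $\Sigma_\Pi$ does not depend on the basis, and $\tr\Sigma_\Pi\le m+1$. Removing its top eigenvectors once is not enough, because the removal changes the form and can create new large eigenvalues.

\begin{lemma}[Heavy directions]\label{lem:heavy}
Let $\sigma\ge d$. There is a procedure that either fails or returns a block-diagonal projection $\Pi_0$ with $\rank(I-\Pi_0)=\wt O(m/\sigma)$. With probability $1-O(1/d)$, it returns such a projection with $\Sigma_{\Pi_0}\preceq\sigma I$. It uses $O(d)$ changes of basis, blockwise spectral decompositions, subspace embeddings and $m\times m$ factorizations.
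\end{lemma}
\begin{proof}
Let $\Gamma$ be a large constant multiple of $\log^3n$. Put $v(\Pi)=\log\det F_\Pi$, in a fixed basis of $V$, and $x_\lambda(\Pi)=\tr[(\Sigma_\Pi-\lambda I)_+]$.

{\bf Step 1: the potential.} Let $\Xi\preceq\Pi$ be a projection. The form $F_\Pi-F_{\Pi-\Xi}$ equals $2\|\Xi e\Pi\|_F^2-\|\Xi e\Xi\|_F^2$. Relative to $F_\Pi$, its eigenvalues lie in $[0,1-n^{-2}/2]$, and their sum lies between $\tr[\Xi\Sigma_\Pi]$ and $2\tr[\Xi\Sigma_\Pi]$. Hence
\begin{equation}\label{eq:det}
\tr[\Xi\Sigma_\Pi]\le v(\Pi)-v(\Pi-\Xi)\le\Gamma\tr[\Xi\Sigma_\Pi].
\end{equation}

{\bf Step 2: one round.} Fix a threshold $\lambda\ge2\Gamma$. Using Fact~\ref{fac:embed}, sample $B=\sum_iz_iB_i$, where $z$ is centered Gaussian with covariance between $I$ and $2I$. Then $\Sigma_\Pi\preceq\E B^2\preceq2\Sigma_\Pi$. Let $\Xi$ be the spectral projection of $B^2$ for $(\lambda,\infty)$, and replace $\Pi$ by $\Pi-\Xi$.

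The \emph{mass} of the round is $u=\tr[\Xi B^2]$. It satisfies $u\ge\lambda\rank\Xi$, and $\E u\ge x_\lambda(\Pi)$ by Jensen's inequality.

Let $A=(\Sigma_\Pi+I)^{1/2}$ and $M=\int_0^\infty\exp(-tA)B\exp(-tA)\,\mathrm dt$, so that $B=AM+MA$. For a unit vector $x$, Minkowski's inequality gives
\[
(\E|Mx|^2)^{1/2}\le\sqrt2\int_0^\infty\exp(-t)\min\{\|A\|,1/t\}\,\mathrm dt=O(\log n).
\]
By Fact~\ref{fac:series}, with high probability $4\|M\|^2\le\Gamma$. Call the round \emph{good} if this holds and the embedding succeeded. In a good round, every unit eigenvector $x$ of $B$ has
\[
x^\top B^2x=(x^\top Bx)^2=(2x^\top AMx)^2\le\Gamma(x^\top\Sigma_\Pi x+1).
\]
Summing over an eigenbasis of the range of $\Xi$, and using $\lambda\ge2\Gamma$ and Eq.~\eqref{eq:det}, we get
\[
u\le2\Gamma(v(\Pi)-v(\Pi-\Xi)).
\]

{\bf Step 3: one stage.} Starting from $\Pi$, run $d$ rounds with threshold $\lambda$. Output the projection $\Pi'$ held at the beginning of a uniformly random round. Let $\lambda'=\lambda/(4\Gamma^2)$. Suppose an initial sequence of good rounds has total mass $\overline u$ and removes $\overline\Xi$. Then
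\[
\overline u\le2\Gamma^2\tr[\overline\Xi\,\Sigma_\Pi]\le2\Gamma^2\big(x_{\lambda'}(\Pi)+\lambda'\rank\overline\Xi\big)\le2\Gamma^2x_{\lambda'}(\Pi)+\overline u/2,
\]
where the first step follows from Step 2 and Eq.~\eqref{eq:det}. So $\overline u\le4\Gamma^2x_{\lambda'}(\Pi)$, and $\rank\overline\Xi\le4\Gamma^2(m+1)/\lambda$.

Given a successful embedding, $\E u^2=O(m^2)$. By Cauchy--Schwarz, restricting to good rounds therefore loses only $O(n^{-3})$ in the bound $\E u\ge x_\lambda(\Pi)$. Averaging over the $d$ rounds,
\[
\E\,x_\lambda(\Pi')\le(4\Gamma^2/d)\,x_{\lambda'}(\Pi)+O(n^{-3}).
\]

{\bf Step 4: all stages.} Start from $I$ and run $2\ell$ stages, with thresholds that grow by the factor $4\Gamma^2$ and end at $\sigma/2$. All thresholds are at least $\sigma/\log^{O(\ell)}n\ge2\Gamma$. If all rounds are good, the removed rank is $\wt O(m/\sigma)$. The procedure fails if this bound is exceeded. Finally,
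\[
\E\,x_{\sigma/2}(\Pi_0)\le(m+1)(4\Gamma^2/d)^{2\ell}+O(n^{-3})=\wt O(1/n),
\]
and $x_{\sigma/2}(\Pi_0)\le1$ implies $\Sigma_{\Pi_0}\preceq\sigma I$. Markov's inequality completes the proof.
\end{proof}

From now on we condition on $\Sigma_{\Pi_0}\preceq\sigma I$ in every class that has split blocks. Only the rotations $Q$ remain random. Let $\nu=\Lambda^{-1/4}$. We write $\lesssim$ for an inequality up to a factor $d^{O(1)}$ whose exponent does not depend on $C_0$. For a split block of size $r$ and weight $w$, put $k=K/w$. Since $K\le K_+$,
\begin{equation}\label{eq:small}
\sigma(1+k)\le\nu^4r.
\end{equation}

\subsection{One fixed matrix}

Let $\N=\T^*\T-\mathrm{Id}$. It vanishes on unsplit blocks. On a split block, put $A^\circ=\Pi A\Pi-\mu(A)\Pi$. The map $\T$ sends the components $A-\Pi A\Pi$, $\mu(A)\Pi$ and $A^\circ$ to mutually orthogonal matrices, and it is isometric on the first two. Hence
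\begin{equation}\label{eq:noise}
\N A=d\sum_{q=1}^dQ_qQ_q^\top A^\circ Q_qQ_q^\top-A^\circ=\sum_{j=2}^d\mathsf R_jA^\circ\mathsf R_j,\qquad\mathsf R_j:=\sum_{q=1}^d\mathsf H_{jq}Q_qQ_q^\top,
\end{equation}
where $\mathsf H$ is a $d\times d$ Hadamard matrix whose first row is all ones. Each $\mathsf R_j$ is a uniformly rotated reflection of trace zero on the range of $\Pi$, which has dimension $p=dh$.

Traceless symmetric matrices form an irreducible representation of $SO(p)$, so the self-adjoint operator $\E\N$ acts on them as a scalar. Taking traces,
\begin{equation}\label{eq:mean}
\E\N A=\Big(d\cdot\frac{p(h+1)/2-1}{p(p+1)/2-1}-1\Big)A^\circ=O(d/p)\cdot A^\circ.
\end{equation}

Call $\psi:\R\to\R$ \emph{$\beta$-regular} if $\psi(0)=\psi'(0)=0$ and $|\psi'|,|\psi''|,|\psi'''|\le\beta$.

\begin{lemma}[Spectral functions of a fixed matrix]\label{lem:fixed}
Fix $A$ with $\|A\|_{(K)}\le6$. With probability $1-n^{-10}$, for every $\beta$-regular $\psi$ and every $Z$ with $\|Z\|_2\le\sqrt K$,
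\[
|\tau(\psi(\T A+Z))-\tau(\psi(A))|\le d^{O(1)}\beta\nu K+O(\beta\sqrt K\|Z\|_2).
\]
On the same event, $A\succeq-I$ implies $\T A\succeq-(1+d^{O(1)}\nu)I$.
\end{lemma}
\begin{proof}
Write $A=P+E$, where $P$ carries the eigenvalues of absolute value above $\nu$. By Fact~\ref{fac:compare}, $\|E\|_2^2=O(K)$, $\|P\|_1=O(K/\nu)$ and $\rk P=O(K/\nu^2)$.

Consider a split block. Let $V\in\R^{r\times\rho}$ be an orthonormal eigenbasis of the range of $P$ in it. By Eq.~\eqref{eq:small}, $\rho\lesssim\nu^2r$. For fixed unit vectors $x,x'$, the quantity
\[
x^\top(W_qW_q^\top-I)x'=x^\top(dQ_qQ_q^\top-\Pi)x'
\]
has mean zero, and by Fact~\ref{fac:haar} it is subgaussian with parameter $\lesssim r^{-1/2}$. With the stated probability, the following hold for all split blocks and all $q$:
\begin{align*}
\|V^\top W_qW_q^\top V-I\|&\lesssim\nu,&\|EW_qW_q^\top V\|_F&\lesssim\nu\|E\|_F,&|\tr[E\,\N E]|&\lesssim\nu\|E\|_F^2.
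\end{align*}
Here $E$ stands for its restriction to the block. The first bound uses a net of size $9^\rho$. The second uses $EV=0$ and the entrywise bound in an eigenbasis of $A$. The third uses Fact~\ref{fac:haar} and Eq.~\eqref{eq:mean}.

By the first bound and Ostrowski's theorem, the nonzero eigenvalues of $(\T_0P)_q$ are those of $P$, each multiplied by a factor $1\pm d^{O(1)}\nu$.

Let $\wt E$ be the compression of $\T E$ to the kernel of $\T_0P$. We have $\|\wt E\|\le\|\T E\|\lesssim\nu$. The range of $(\T_0P)_q$ is spanned by the nearly orthonormal columns of $W_q^\top V$. So the second bound, together with $|\mu(E)|\le\|E\|_F/\sqrt p$, gives $\|\T E-\wt E\|_2\lesssim\nu\sqrt K$. The third bound then gives $|\|\wt E\|_2^2-\|E\|_2^2|\lesssim\nu K$. Also $|\mu(P)|\lesssim k/(\nu r)\le\nu^3$ in every split block. Hence $\|(\T-\T_0)P\|\lesssim\nu^3$ and $\|(\T-\T_0)P\|_2^2\lesssim\nu^3\|P\|_1\lesssim\nu^2K$. Altogether,
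\[
\T A=\wt A+Z_0,\qquad\wt A:=\T_0P+\wt E,\qquad\|Z_0\|\lesssim\nu,\qquad\|Z_0\|_2\lesssim\nu\sqrt K.
\]
The two summands of $\wt A$ have orthogonal ranges. This proves the claim about the smallest eigenvalue.

Since $|x\psi'(x)|\le\beta\min\{x^2,|x|\}$, we have $|\tau(\psi(\T_0P))-\tau(\psi(P))|\lesssim\beta\nu K$. By Taylor's theorem, $\tau(\psi(\wt E))$ and $\tau(\psi(E))$ are both within $d^{O(1)}\beta\nu K$ of $\frac12\psi''(0)\|E\|_2^2$. Finally, for any $Z'$,
\[
|\tau(\psi(\wt A+Z'))-\tau(\psi(\wt A))|\le\|\psi'(\wt A)\|_2\|Z'\|_2+\beta\|Z'\|_2^2,
\]
and $\|\psi'(\wt A)\|_2^2\le\beta^2\Psi(\wt A)=O(\beta^2K)$. Take $Z'=Z_0+Z$.
\end{proof}

\subsection{Estimates on the whole subspace}

Let $\mathcal K=\{e\in L:\|e\|_{(K)}\le1\}$ and $e_\Pi=\Pi e\Pi$. There are at most $\ell+1$ classes, so it suffices to treat one. In this subsection all matrices are restricted to a fixed class that has split blocks.

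Let $e_i$ and $B_i$ be as above for the projection $\Pi_0\succeq\Pi$, and put $\B z=\sum_iz_iB_i$. We have $\|\B z\|_F\le|z|$. By Fact~\ref{fac:series}, $\E\|\B g\|\lesssim\sqrt\sigma$ for a standard Gaussian $g$.

An element $e\in\mathcal K$ can be written as $P+E$ with $\|P\|_*\le k$ and $\|E\|_F\le\sqrt k$. Its coordinates in the basis $(e_i)$ are $z_i=\tr[B_ie]+n^{-2}\tr[e_ie]$. The second terms form a vector of length at most $\|e\|_F/n\le2\sqrt k$. Hence
\begin{equation}\label{eq:coordinates}
e_\Pi=\Pi(\B z)\Pi,\qquad z\in\mathcal Z:=\{(\tr[B_iP])_i:\|P\|_*\le k\}+\{z':|z'|\le3\sqrt k\}.
\end{equation}

\begin{lemma}[Chaining]\label{lem:chain}
Let $(X_e)_{e\in\mathcal K}$ be smooth functions of the rotations, with $X_0=0$. Suppose that the gradient of $X_e-X_{e'}$ has norm $\lesssim(k+\sqrt k)\min\{1,\|e_\Pi-e'_\Pi\|\}$. Then $\E\sup_e|X_e-\E X_e|\lesssim\nu k$.
\end{lemma}
\begin{proof}
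The first summand of $\mathcal Z$ has Gaussian width $k\,\E\|\B g\|\lesssim k\sqrt\sigma$. By Sudakov's inequality, $\mathcal Z$ is covered by $\exp(d^{O(1)}k\sigma)$ Euclidean balls of radius $4\sqrt k$. Apply the dual Sudakov inequality to each ball, with the seminorm $\|\B\cdot\|$. For $t\le1$, the covering numbers of $\{e_\Pi:e\in\mathcal K\}$ in operator norm then satisfy $\log\mathsf N(t)\lesssim k\sigma/t^2$. For $t<n^{-5}$ we use the volume bound $\log\mathsf N(t)=O(m\log(1/t))$ instead. Since $k\ge n^{-2}$, we obtain $\int_0^1\sqrt{\log\mathsf N(t)}\,\mathrm dt\lesssim\sqrt{k\sigma}$. By Fact~\ref{fac:haar}, Dudley's inequality and Eq.~\eqref{eq:small},
\[
\E\sup_e|X_e-\E X_e|\lesssim(k+\sqrt k)\sqrt{k\sigma/r}\le2\nu^2k.\qedhere
\]
\end{proof}

\begin{lemma}[Spectral functions on the subspace]\label{lem:uniform}
Let $\psi(x)$ be $\sqrt{1+x^2}-1$ or $x^2/(1+x^2)$. Then $\E\sup_{e\in\mathcal K}|\tau(\psi(\T e_\Pi))-\tau(\psi(e_\Pi))|\lesssim\nu K$.
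\end{lemma}
\begin{proof}
Let $X_e=\tau(\psi(\T e_\Pi))/w$. The maps $\T$ and $\T^*$ have norm $d^{O(1)}$ in each of $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$, so $0\le X_e\lesssim k$ always. Lemma~\ref{lem:fixed} therefore gives $|\E X_e-\tau(\psi(e_\Pi))/w|\lesssim\nu k$. It remains to check the hypothesis of Lemma~\ref{lem:chain}.

We have $X_e=\mathsf f(A)$, where $A$ has the blocks $Q^\top eQ$, and $\mathsf f$ is a multiple of $\tr\psi$ composed with a fixed linear map. The function $\psi'$ is bounded. It is also operator Lipschitz, because $\psi''$ has an integrable Fourier transform. Hence
\[
\|\nabla\mathsf f(A)-\nabla\mathsf f(A')\|\lesssim\min\{1,\|A-A'\|\},\qquad\|\nabla\mathsf f(A')\|\lesssim1,\qquad\|\nabla\mathsf f(A')\|_F\lesssim\|A'\|_F.
\]
Up to sign, the gradient of $X_e$ with respect to the rotations is the commutator $[\nabla\mathsf f(A),A]$. So the gradient of $X_e-X_{e'}$ is
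\[
[\nabla\mathsf f(A)-\nabla\mathsf f(A'),A]+[\nabla\mathsf f(A'),A-A'].
\]
Since $\|A\|_F,\|A'\|_F\le k+\sqrt k$, both terms have Frobenius norm $\lesssim(k+\sqrt k)\min\{1,\|A-A'\|\}$.
\end{proof}

\begin{lemma}[Inner products]\label{lem:linear}
For a fixed $A$ with $\|A\|_{(K)}\le6$, we have $\E\sup_{e\in\mathcal K}|\langle A,\N e\rangle|\lesssim\nu K$.
\end{lemma}
\begin{proof}
Split the spectrum of $A$ at absolute value $1$. This gives $A=P+E$ with $\|P\|_*=O(k)$, $\|E\|\le1$ and $\|E\|_F^2=O(k)$.

{\bf The bounded part.} Let $X_e=\tr[E\,\N e]$. By Eq.~\eqref{eq:mean}, $|\E X_e|\lesssim\sqrt k(k+\sqrt k)/r\lesssim\nu k$. The gradient of $X_e$ has norm at most $\|[\N E,e_\Pi]\|_F+\|[\N e,E_\Pi]\|_F$, which is $\lesssim\min\{\sqrt k\|e_\Pi\|,\|e_\Pi\|_F\}$. As $X_e$ is linear in $e$, Lemma~\ref{lem:chain} applies and gives $\E\sup_e|X_e|\lesssim\nu k$.

{\bf The spikes.} Expanding $P$ in eigenvectors, it suffices to show that $\E\sup_e|u^\top(\N e)u|\lesssim\nu$ for a fixed unit vector $u$ in the range of $\Pi$ in one split block. We have $|\mu(e)|\le(k+\sqrt{kp})/p\lesssim\nu$. By Eq.~\eqref{eq:noise}, it remains to bound $\sup_e|\xi^\top e\xi|$ for $\xi=\mathsf R_ju$.

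The law of the unit vector $\xi$ is invariant under rotations that fix $u$. By Fact~\ref{fac:haar}, $|u^\top\xi|\lesssim r^{-1/2}$ with high probability. So we can couple $\xi$ with a standard Gaussian $g$ in the range of $\Pi$, by aligning their components orthogonal to $u$. With high probability this gives $\xi=\alpha g+\alpha'u$ with $|\alpha|,|\alpha'|\lesssim r^{-1/2}$. The exceptional event is negligible because $\|e\|=O(n)$. Outside it,
\begin{equation}\label{eq:chaos}
|\xi^\top e\xi|\lesssim|\mu(e)|+\frac1r\big(|g^\top eg-\E g^\top eg|+|u^\top eg|+\|e\|\big).
\end{equation}

Let $g'$ be an independent copy of $g$. For a fixed $x$ in the range of $\Pi$, let $V_x$ be the matrix with columns $B_ix$. The vector $v=V_x^\top g'$ is Gaussian with covariance at most $V_x^\top V_x$. By Eq.~\eqref{eq:coordinates},
\begin{equation}\label{eq:decoupled}
\E\sup_e|x^\top eg'|\le k\,\E\|\B v\|+3\sqrt k\,\E|v|\lesssim k\sqrt\sigma\|V_x\|+\sqrt k\|V_x\|_F.
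\end{equation}
We have $\|V_x\|_F^2\le\sigma|x|^2$. The Gaussian matrix $V_g$ has $\E V_gV_g^\top\preceq\sigma I$ and $\E V_g^\top V_g\preceq I$, so $\E\|V_g\|\lesssim\sqrt\sigma$ by Fact~\ref{fac:series}.

Now $g^\top eg-g'^\top eg'=(g+g')^\top e(g-g')$, and $g+g'$ is independent of $g-g'$. Jensen's inequality and Eq.~\eqref{eq:decoupled} with $x=g$ give
\[
\E\sup_e|g^\top eg-\E g^\top eg|\le2\,\E\sup_e|g^\top eg'|\lesssim k\sigma+\sqrt{k\sigma r}.
\]
The same bound holds for $\E\sup_e|u^\top eg|$, by Eq.~\eqref{eq:decoupled} with $x=u$, and for $\|e\|\le k+\sqrt k$. By Eq.~\eqref{eq:small}, it is $\lesssim\nu r$. Substituting into Eq.~\eqref{eq:chaos} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pinch}}

\begin{proof}
By Fact~\ref{fac:compare}, $\|A\|_{(K)}\le6$. Choose $C_0$ so large that every quantity $d^{O(1)}\nu$ in this section is at most $\varepsilon/d$. By Markov's inequality, with probability $1-O(1/d)$ the suprema in Lemmas~\ref{lem:uniform} and~\ref{lem:linear}, summed over the classes, are at most $\varepsilon K$. We assume this and the event of Lemma~\ref{lem:fixed}.

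{\bf Part 1.} On a split block, $\|\T A-\T_0A\|\le d|\mu(A)|\lesssim\nu$. For $x\ge-1-\delta/4$ we have $1+tx\ge\delta/4$. So $tx-\log(1+tx)$ extends from this half-line to an $O(\delta^{-3})$-regular function. By Lemma~\ref{lem:fixed}, the spectrum of $\T A+Z$ lies in the half-line, and
\[
\Phi(t(\T A+Z))\le\Phi(tA)+O(\delta^{-3}d^2\varepsilon K)\le\Phi(A)+\delta K/2.
\]

{\bf Part 2.} This is Lemma~\ref{lem:linear}.

{\bf Part 3.} The matrix $\T e_\Pi$ is a compression of $\T e$, and compression increases neither $\|\cdot\|_{(K)}$ nor $\Psi$. The rest of $e$ can be read from $\T e$: with $e'=\T_0^*\T e$ we have $e-e_\Pi=e'-\Pi e'\Pi$. By Fact~\ref{fac:T0},
\[
\|e-e_\Pi\|_{(K)}\le2d\|\T e\|_{(K)},\qquad\Psi(e-e_\Pi)\le4d\,\Psi(\T e).
\]
Suppose that $\|e\|_{(K)}=1$ and $\|\T e\|_{(K)}<1/(4d)$. By Lemma~\ref{lem:uniform} and Fact~\ref{fac:compare}, $\Hub(e_\Pi)\le\Hub(\T e_\Pi)+\varepsilon K=O(K/d)$, so $\|e_\Pi\|_{(K)}=o(1)$. Then $\|e\|_{(K)}\le1/2+o(1)$, a contradiction. This proves the first claim.

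For the second claim, let $e\in\mathcal K$. The function $x^2/(1+x^2)$ lies between $\frac12\min\{x^2,1\}$ and $\min\{x^2,1\}$. So Lemma~\ref{lem:uniform} gives $\Psi(e_\Pi)\le2\Psi(\T e)+2\varepsilon K$. Finally, $\Psi(e)\le2\Psi(e_\Pi)+2\Psi(e-e_\Pi)$.
\end{proof}

\appendix
\section{Initialization and Primal Recovery}\label{sec:init}

In this appendix $n$ is the original matrix dimension. We use the following standard reduction.

\begin{lemma}[{\cite[Lemma A.1]{hjs22}, following \cite{jkl20}}]\label{lem:init}
Under the assumptions of Theorem~\ref{thm:main}, define an SDP of order $n+2$ by
\begin{gather*}
\overline A_i=\diag(A_i,\,0,\,b_i/R-\tr A_i)\quad(i\le m),\qquad\overline A_{m+1}=\diag(I_n,1,0),\\
\overline b=(b/R,\,n+1),\qquad\overline C=\diag(\epsilon C/\|C\|,\,0,\,-1).
\end{gather*}
Then $I$ is primal feasible, and $S_{\rm in}=\overline A_{m+1}-\overline C$ is a dual slack with $\|S_{\rm in}-I\|\le\epsilon$. If a feasible primal-dual pair has duality gap at most $\epsilon^2$, then $R$ times the leading $n\times n$ block of its primal matrix satisfies Eq.~\eqref{eq:output}.
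\end{lemma}

If $C=0$, we read $C/\|C\|$ as $0$.

\begin{lemma}[Outer loop]\label{lem:outer}
A matrix satisfying Eq.~\eqref{eq:output} can be computed with an expected $O(\log(n/\epsilon))$ calls to $\textsc{Center}(\cdot,\cdot,0)$ on instances with $m+1$ variables and one block of order $O(n)$, and $O(mn^{2+\gamma})$ further time per call.
\end{lemma}
\begin{proof}
Let $\overline n=n+2$ and $\A y=\sum_iy_i\overline A_i$, which is injective. By Fact~\ref{fac:gap}, the instance $(\A,\overline C,\eta\overline b)$ has a center $S_\eta$ for every $\eta>0$. The matrix $S_1^{-1}-I$ is orthogonal to $S_1-S_{\rm in}$, so
\[
J(I,S_1)=\langle I-S_1^{-1},S_{\rm in}-I\rangle\le\tfrac12(\overline n+\tr S_1^{-1})\le\tfrac12(3\overline n+J(I,S_1)).
\]
Hence $J(I,S_1)\le3\overline n$. Likewise, $\langle S_\eta^{-1}-S_{2\eta}^{-1}/2,\,S_\eta-S_{2\eta}\rangle=0$ gives $\tr[S_\eta^{-1}S_{2\eta}]+\frac12\tr[S_{2\eta}^{-1}S_\eta]=\frac32\overline n$. Hence $J(S_\eta,S_{2\eta})\le\overline n$.

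Append a constant identity block to the slack, so that its order becomes $(d+1)^\ell\ge3\overline n$ for the smallest suitable power of two $d$. This order is $O(n)$, and the divergences do not change. Call \textsc{Center} for $\eta=1$ starting from $I$, and then for $\eta=2,4,\dots$ starting from the previous slack, until $\eta\ge2\overline n/\epsilon^2$.

After each call, check that $S=S(y)\succ0$. Form the exact Hessian $H$ and the Newton step $z=H^{-1}(\A^*S^{-1}-\eta\overline b)$, in time $O(mn^{2+\gamma})$. Repeat the call unless $\|z\|_H\le\overline n^{-9}$. An accurate vector passes this test, and any vector that passes it satisfies the promise of the next call. By Theorem~\ref{thm:correct}, each value of $\eta$ needs $O(1)$ calls in expectation.

At the end, drop the padding and put $\overline X=\eta^{-1}(S^{-1}-S^{-1}(\A z)S^{-1})$. Then $\A^*\overline X=\overline b$. Since $\|S^{-1/2}(\A z)S^{-1/2}\|_F=\|z\|_H\le1$, we have $\overline X\succeq0$ and $\tr[\overline XS]\le2\overline n/\eta\le\epsilon^2$. Lemma~\ref{lem:init} completes the proof.
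\end{proof}

\end{document}
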